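\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\W}{\Omega}
\newcommand{\al}{\alpha}
\newcommand{\lb}{\lambda}\newcommand{\e}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\Rb}{\mathbb{R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}

\begin{document}

\title{Characteristic Forms and Differentiable Rigidity\\
of Hyperbolic Lattice Actions on Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\G$ be a cocompact lattice of isometries of real hyperbolic space of
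dimension at least $3$. We prove that its action on the sphere at infinity is
locally rigid: every $C^r$ action, $r\ge2$, which is $C^2$-close to it is
$C^r$-conjugate to it. In dimension $2$ we extend Ghys' rigidity theorem for
Fuchsian groups from class $C^3$ to class $C^2$. The main tool is a positive,
tensor-valued analogue of the characteristic form $c_1^q$ which enters the
Godbillon-Vey class.
\end{abstract}

\section{Introduction}

\'E. Ghys showed in \cite{gh92,gh93} that the action of a cocompact Fuchsian
group on the circle has no smooth deformations besides those coming from
Teichm\"uller space. Our aim is to establish the corresponding local rigidity
statement for hyperbolic lattices in all higher dimensions.

We begin with what is known. Let $X$ be the real hyperbolic space of dimension
$q+1$, let $S=S^q$ be its boundary, and let $\G$ be a discrete cocompact group
of isometries of $X$. Denote by $\rho_0$ the action of $\G$ on $S$. Sullivan
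\cite{su85} proved that any action $\rho$ which is $C^1$-close to $\rho_0$ on
a finite generating set has the form
\begin{equation}\label{conj}
\rho(\g)=\phi\,\rho_0(\g)\,\phi^{-1}
\end{equation}
for a homeomorphism $\phi$ of $S$. When $q=1$, Ghys proved that an action
\eqref{conj} of class $C^r$, $r\ge3$, is $C^r$-conjugate to a Fuchsian one.
He constructs an invariant projective structure by means of the Schwarzian
derivative, and this does not cover the case $r=2$.

When $q\ge2$ the lattice cannot be deformed, and the problem is whether $\phi$
itself must be smooth. The analogous problem for cocompact lattices of higher
rank was solved by Katok and Spatzier \cite{ks97}, and for projective actions
on spheres of large dimension by Kanai \cite{ka96}. In rank one, Yue
\cite{yu95} obtained a smooth conjugacy under additional hypotheses on $\rho$,
and Asaoka \cite{as15} proved local rigidity of the related action of the
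parabolic subgroup on $\G\backslash SO_0(q+1,1)$. To our knowledge the local
rigidity of $\rho_0$ has remained open; see \cite{fi07} for a survey of these
questions. The obstacle is that the derivative cocycle now takes values in
$GL_q(\Rb)$. Under a small perturbation the conformal distortion of long words
could grow exponentially. This does happen for the $C^{1+\al}$ actions on
boundaries of divisible convex sets \cite{be04}.

We prove that \emph{for $q\ge2$ and every $C^r$ action $\rho$ which is
$C^2$-close to $\rho_0$, the homeomorphism $\phi$ is a $C^r$ diffeomorphism}
(Theorem \ref{main}). Here $r=2,3,\dots,\infty$ or $\omega$. We also prove that
\emph{Ghys' theorem holds for $r=2$} (Theorem \ref{circle}).

The method shares the simplicial connection and the weight truncation with
Gorokhovsky's construction of secondary characteristic
classes \cite{go02}. There one pulls back differential forms on the structure
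group by the cocycle of an equivariant bundle. Combined with the simplicial
connection $\sum t_i\theta_i$ of Dupont \cite{du76}, this gives a
characteristic map on the Weil algebra, truncated at the dimension $q$ of the
manifold acted on. Cohomology classes come from invariant expressions in the
curvature. We apply a similar pull-back to the derivative cocycle of $\rho$,
and we keep also the expressions of top weight $q$ which are \emph{not}
invariant.

More precisely, each point $x\in S$ gives a map from the exterior algebra on
the entries of the curvature to closed forms on $X$. We replace one factor of
$c_1^q$ by a suitable other entry. For $\rho_0$ the resulting $q$-form is
positive on the horospheres centered at $x$, and positivity survives a
$C^2$-small perturbation. The size of this form is the Jacobian times the
conformal distortion. Since it is closed, Stokes' formula bounds the mean
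distortion of arbitrarily long words. From this bound we obtain an invariant
conformal structure.

Several other ideas are borrowed. The cocycle of connections was used for
rigidity questions by Kanai \cite{ka96}. Forms of top weight were treated as
transverse measures by Duminy and by Heitsch and Hurder \cite{hh84}. The
construction of a measurable invariant conformal structure, and its blow-up
at a point of approximate continuity, follow Sullivan \cite{su81} and Tukia
\cite{tu86}, who assume a uniform bound on the distortion. The passage from a
$C^1$ to a $C^r$ conjugacy is Sternberg's argument \cite{st57}.

Here is the plan. Section \ref{S:map} defines the characteristic map of an
action. In Section \ref{S:prop} we prove positivity and the distortion
estimate. The conformal structure is constructed in Section \ref{S:conf}, and
local rigidity is deduced in Section \ref{S:rig}. Section \ref{S:circle}
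treats the circle, and Section \ref{S:weil} compares our forms with the usual
secondary classes.

\section{Characteristic map of an action}\label{S:map}

In this section $q\ge1$ and $\rho$ is any action of $\G$ on $S$ by $C^2$
diffeomorphisms. Throughout the paper $C$ denotes constants which may depend
on $\rho$.

For $z\in X$ and $\xi\in S$ let $e(z,\xi)\in T_zX$ be the unit vector pointing
to $\xi$. Let $g^0_z$ be the round metric on $S$ for which $e(z,\cdot)$ is an
isometry onto the unit sphere, and let $\nabla^0_z$ be its Levi-Civita
connection. Choose a smooth compactly supported function $\lb\ge0$ on $X$ with
$\sum_\g\lb(\g^{-1}z)=1$. Put $D=\supp\lb$, so that $\G D=X$, and fix $o\in D$.
Define
\begin{equation}\label{defg}
g_z=\sum_{\g}\lb(\g^{-1}z)\,\rho(\g)_*g^0_{\g^{-1}z},\qquad
\nabla_z=\sum_{\g}\lb(\g^{-1}z)\,\rho(\g)_*\nabla^0_{\g^{-1}z}.
\end{equation}
Thus $g_z$ is a $C^1$ metric and $\nabla_z$ is a continuous torsion-free
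connection on $S$. Both depend smoothly on $z$, and
\begin{equation}\label{equiv}
\rho(\g)_*g_z=g_{\g z},\qquad \rho(\g)_*\nabla_z=\nabla_{\g z}.
\end{equation}
For $\rho=\rho_0$ they equal $g^0_z$ and $\nabla_z^0$. Write $|\cdot|_z$ for
the norms defined by $g_z$. Let $dx$ be the volume density of $g_o$ and
$j(z,x)\,dx$ that of $g_z$.

Fix $x\in S$ and put $V_x=S^2T_x^*S\otimes T_xS$. Pulling back forms with
constant coefficients by the map $z\mapsto(\nabla_z-\nabla_o)(x)\in V_x$, we get
a homomorphism
\begin{equation}\label{chi}
\chi_x:\Lambda^*V_x^*\to\{\text{closed smooth forms on }X\},
\end{equation}
which we call the characteristic map. Its image is generated by the entries of
the $V_x$-valued $1$-form
\[
\W=d\nabla_z(x).
\]
Here and below the exterior derivative is taken in $z$, with $x$ fixed.

The norms of $dg_z$ and $\W$, taken with respect to $g_z$ and the hyperbolic
metric, are continuous $\G$-invariant functions on $X\times S$. Hence they are
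bounded:
\begin{equation}\label{bounds}
g_{z'}\le e^{Cd(z,z')}g_z,\qquad |\W(v)(a,b)|_z\le C|v|\,|a|_z|b|_z .
\end{equation}

We need two combinations of the entries of $\W$. For $a\in T_xS$ put
\begin{equation}\label{defP}
P(a)=\frac1q\tr\bigl(b\mapsto\W(a,b)\bigr),\qquad
\Theta(a)=2P(a)\,a-\W(a,a).
\end{equation}
These are closed $1$-forms on $X$, with values in $\Rb$ and in $T_xS$
respectively.

\begin{lemma}\label{model}
Let $\rho=\rho_0$ and $e=e(z,x)$. Let $\pi:T_zX\to e^\perp\cong T_xS$ be the
orthogonal projection. Then for $v\in T_zX$
\[
dg_z(v)=2\langle v,e\rangle g_z,\qquad
P(a)(v)=g_z(\pi v,a),\qquad \Theta(a)(v)=|a|_z^2\,\pi v .
\]
\end{lemma}
\begin{proof}
We have $g^0_z=\exp(2u)\,g^0_o$, where $u(z,x)$ is the logarithm of the
Poisson kernel $(1-|z|^2)/|z-x|^2$ of the ball model centered at $o$. Since
$du(v)=\langle v,e\rangle$, the first formula follows. The gradient of the
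function $e\mapsto\langle v,e\rangle$ on the unit sphere is $\pi v$. So the rule
for a conformal change of the Levi-Civita connection gives
\[
\W(v)(a,b)=g_z(\pi v,a)\,b+g_z(\pi v,b)\,a-g_z(a,b)\,\pi v .
\]
The trace in $b$ is $q\,g_z(\pi v,a)$, and we get the other two formulas.
\end{proof}

\section{Properties of the characteristic forms}\label{S:prop}

In Sections \ref{S:prop} and \ref{S:conf} we assume $q\ge2$. We use
Sullivan's stability theorem \cite[\S9]{su85} (see also \cite{kkl}) in the
following form. \emph{For every $\delta>0$, each action sufficiently
$C^1$-close to $\rho_0$ satisfies \eqref{conj} for a homeomorphism $\phi$ which
moves every point by less than $\delta$.} Such a $\phi$ is unique: a
homeomorphism commuting with $\rho_0$ fixes the attracting fixed points of
loxodromic elements, and these are dense.

Fix $\e>0$ with $(1+\e)^q\le3/2$. In particular $\e<1/3$.

\begin{lemma}\label{close}
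If $\rho$ is sufficiently $C^2$-close to $\rho_0$, then the following holds
for all $(z,x)\in X\times S$. Put $e=e(z,\phi^{-1}x)$. There is a linear map
$\pi:T_zX\to(T_xS,g_z)$, zero on $e$ and isometric on $e^\perp$, such that for
all unit vectors $v\in T_zX$ and $a\in(T_xS,g_z)$
\begin{gather}
|dg_z(v)(a,a)-2\langle v,e\rangle|\le\e,\label{c1}\\
|P(a)(v)-g_z(\pi v,a)|\le\e,\qquad |\Theta(a)(v)-\pi v|_z\le\e .\label{c2}
\end{gather}
\end{lemma}
\begin{proof}
By \eqref{conj} and \eqref{equiv} the assertions for $(z,x)$ and for
$(\g z,\rho(\g)x)$ are equivalent. So we may assume $z\in D$. Near $D$ only
finitely many $\g$ occur in \eqref{defg}. Hence, as $\rho\to\rho_0$ in $C^2$,
the tensors $g_z$, $dg_z$, $\W$ converge uniformly on $D\times S$ to those of
$\rho_0$. Also $e(z,\phi^{-1}x)\to e(z,x)$ uniformly. Take the map $\pi$ of
Lemma \ref{model}. Precede it by a small rotation sending $e(z,\phi^{-1}x)$ to
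$e(z,x)$, and follow it by an isometry $(T_xS,g_z^0)\to(T_xS,g_z)$ close to the
identity.
\end{proof}

Until the end of Section \ref{S:conf} we assume that $\rho$ is as in
Lemma \ref{close}. Fix $x\in S$, a nonzero vector $a\in T_xS$ and a basis
$a_1,\dots,a_q$ of $T_xS$, with dual basis $\al^1,\dots,\al^q$. Our main object
is the $q$-form
\begin{equation}\label{defw}
w=\al^1\bigl(\Theta(a)\bigr)\wedge P(a_2)\wedge\dots\wedge P(a_q).
\end{equation}
It lies in the image of $\chi_x$, so it is closed. Put
\[
F(z)=|a|_z^2\,|\al^1|_z^2\,|a_1\wedge\dots\wedge a_q|_z .
\]

\begin{lemma}\label{pos}
At every $z\in X$ we have $|w|\le2F(z)$. The restriction of $w$ to the
horosphere through $z$ centered at $\phi^{-1}x$ has norm at least $F(z)/2$.
\end{lemma}
\begin{proof}
Note that $F=|a|_z^2|\al^1|_z|a_2\wedge\dots\wedge a_q|_z$. The form $w$ is
quadratic in $a$, linear in $\al^1$, and linear in $a_2\wedge\dots\wedge a_q$.
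So at a given $z$ we may assume that $a$ and $\al^1$ have norm one and that
$a_2,\dots,a_q$ is an orthonormal basis of $\ker\al^1$. Then $F(z)=1$, and
\[
\al^1\circ\pi,\quad g_z(\pi\,\cdot\,,a_2),\ \dots,\ g_z(\pi\,\cdot\,,a_q)
\]
is an orthonormal coframe of the tangent space $e^\perp$ of the horosphere.
By \eqref{c2} the factors of $w$ differ from these covectors by at most $\e$.
So $w$ differs from their product by at most $(1+\e)^q-1\le1/2$.
\end{proof}

We measure the conformal distortion between $g_z$ and $g_{z'}$ at $x$ by
\[
K(z,z',x)=\tr(g_z^{-1}g_{z'})\,\tr(g_{z'}^{-1}g_z).
\]
This function is $\G$-invariant and symmetric in $z,z'$. By \eqref{bounds} it
changes by a bounded factor when $z$ or $z'$ moves a bounded distance.

Given $x$, identify $X$ with the upper half-space so that $\phi^{-1}x=\infty$
and $o=(0,1)$. Write $z(y,t)=(y,e^{-t})$ for $y\in\Rb^q$, $t\in\Rb$. The metric
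is $dt^2+e^{2t}|dy|^2$, and the horospheres of Lemma \ref{pos} are the level
sets of $t$.

\begin{prop}\label{flux}
For every $R$ there is a constant $C_R$ such that for all $x\in S$ and
$t\ge-R$
\begin{equation}\label{eqflux}
\int_{|y|\le R}K(z(y,t),o,x)\,j(z(y,t),x)\,e^{qt}\,dy\le C_R .
\end{equation}
\end{prop}
\begin{proof}
For $|t|\le R$ this follows from \eqref{bounds}, so let $t\ge0$. Write
$w=u\,dy+dt\wedge\iota_Ydy$, where $dy$ is the Euclidean volume form and $Y$ is
a vector field on $\Rb^q$ depending on $t$. Then
$|w|^2=u^2e^{-2qt}+|Y|^2e^{-2(q-1)t}$, where $|Y|$ is the Euclidean norm. By
Lemma \ref{pos} the function $u$ does not vanish. After changing the sign of
$w$ if necessary, the same lemma gives
\begin{equation}\label{uY}
\tfrac12Fe^{qt}\le u\le2Fe^{qt},\qquad |Y|\le4e^{-t}u .
\end{equation}
The equation $dw=0$ reads $\del_tu=\dv Y$.

Let $\kappa(y)=\exp(-\sqrt{1+|y|^2})$, so that $|\grad\kappa|\le\kappa$, and put
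$\Phi(t)=\int\kappa u\,dy$. We have $d(o,z(y,t))\le|t|+2\log(1+|y|)$. By
\eqref{bounds}, $F/F(o)$ therefore grows at most polynomially in $y$, uniformly
in $x$ and for bounded $t$. Thus $\Phi(0)\le CF(o)$, and we may integrate by
parts:
\[
|\Phi'(t)|=\left|\int\langle\grad\kappa,Y\rangle\,dy\right|\le4e^{-t}\Phi(t).
\]
Hence $\Phi(t)\le e^4\Phi(0)$ for all $t\ge0$. By \eqref{uY},
\begin{equation}\label{fluxF}
\int_{|y|\le R}F(z(y,t))\,e^{qt}dy\le C_R\,F(o).
\end{equation}

Now take a $g_o$-orthonormal basis. Then $|a_1\wedge\dots\wedge a_q|_z=j(z,x)$
and $\sum_{i,k}|a_k|_z^2|\al^i|_z^2=K(z,o,x)$. Apply \eqref{fluxF} with $a=a_k$
and with the basis reordered so that $a_i$ comes first. Summing over $i$ and
$k$ gives \eqref{eqflux}.
\end{proof}

Next we turn this average over horospheres into an average over $S$. For
$t\in\Rb$ let $z_t=z_t(x)$ be the point obtained by moving $z$ the signed
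distance $t$ towards $\phi^{-1}x$.

\begin{cor}\label{mean}
We have $\displaystyle\sup_{t\ge0}\int_SK(o,o_t(x),x)\,dx<\infty$.
\end{cor}
\begin{proof}
Fix $t\ge0$. The measure $dm=j(z,x)\,dz\,dx$ and the function
$k(z,x)=K(z,z_t,x)$ on $X\times S$ are $\G$-invariant. The $\G$-translates of
$\lb(z)$ sum to $1$, and so do those of $\lb'(z,x)=\lb(z_t(x))$. Therefore
\begin{equation}\label{transport}
\int\lb k\,dm=\sum_\g\int\lb\,(\lb'\circ\g)\,k\,dm
=\sum_\g\int(\lb\circ\g^{-1})\,\lb'k\,dm=\int\lb'k\,dm .
\end{equation}
Since $d(z_t,o_t)\le d(z,o)$, the left side is at least
$C^{-1}\int K(o,o_t,x)\,dx$. On the right side fix $x$ and write $z=z(y,s)$.
Then $z_t=z(y,s-t)$ and $dz=e^{qs}dy\,ds$. Where $\lb'\ne0$ we have $z_t\in D$.
There $k\le CK(z,o,x)$, and $|y|\le R$, $|s-t|\le R$ with $R$ depending only on
$D$. By Proposition \ref{flux} the right side is bounded independently of $t$.
\end{proof}

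\section{Invariant conformal structure}\label{S:conf}

\begin{prop}\label{meas}
There is a measurable Riemannian metric $G$ on $S$ whose conformal class is
invariant under $\rho$ almost everywhere.
\end{prop}
\begin{proof}
Put $\hat g_z=j(z,\cdot)^{-2/q}g_z$. This metric has determinant $1$ relative
to $g_o$. If $\mu_1\ge\dots\ge\mu_q$ are the eigenvalues of $g_z$ relative to
$g_o$ at $x$, then the largest eigenvalue of $\hat g_z$ is at most
\[
(\mu_1/\mu_q)^{1/p}\le K(z,o,x)^{1/p},\qquad p=\frac{q}{q-1}>1 .
\]
By Corollary \ref{mean} the tensor fields $H_t(x)=\hat g_{o_t(x)}(x)$ are
bounded in $L^p(dx)$ when $t$ is bounded below. So the averages
$G_T=\frac1T\int_0^TH_t\,dt$ have a weak limit $G$ along some sequence
$T\to\infty$. Positive definite forms of determinant at least $1$ form a closed
convex set. Hence $G$ is positive definite almost everywhere.

Fix $\g\in\G$. By \eqref{equiv},
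\[
(\rho(\g)_*G_T)(x)=j(\g o,x)^{2/q}\,\frac1T\int_0^T\hat g_{(\g o)_t(x)}(x)\,dt .
\]
The rays from $o$ and from $\g o$ to $\phi^{-1}x$ are asymptotic. Thus there is
a continuous function $s(x)$ with $d((\g o)_t,o_{t+s(x)})\to0$ uniformly in
$x$. By \eqref{bounds} we may replace the integrand by $H_{t+s(x)}(x)$, with an
error in the average which tends to $0$ in $L^p$. Removing the shift changes
the average by at most $\frac1T\int|H_t|\,dt$, where the integral is over the
$t$ within $\max|s|$ of $0$ or $T$. This is $O(1/T)$ in $L^p$. Since
$\rho(\g)_*$ is a bounded operator on $L^p$, we get
$\rho(\g)_*G=j(\g o,\cdot)^{2/q}G$.
\end{proof}

To show that this structure is continuous we need to control the nonlinearity
of contracting elements.

\begin{lemma}\label{contr}
Suppose that the ray from $z$ to $\phi^{-1}x$ passes within distance $R$ of
$o$. Then at the point $x$
\[
g_z\le C_R\,e^{-d(z,o)}g_o,\qquad |\nabla_z-\nabla_o|_o\le C_R .
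\]
\end{lemma}
\begin{proof}
Let $z'$ be a point of the ray with $d(z',o)\le R$, so that $z=z'_{-T}$ for
some $T\ge0$. By \eqref{bounds} we may replace $o$ by $z'$. By \eqref{c1},
for $s\ge0$
\[
e^{-(2+\e)s}g_{z'}\le g_{z'_{-s}}\le e^{-(2-\e)s}g_{z'} .
\]
This gives the first estimate. Together with \eqref{bounds} it also shows that
the $g_{z'}$-norm of $\W$ at $z'_{-s}$ is at most
$Ce^{-(2-\e)s}e^{(1+\e/2)s}\le Ce^{-s/2}$. Integration in $s$ gives the second
estimate.
\end{proof}

\begin{prop}\label{chart}
There are an open set $B\subset S$, $B\ne\emptyset$, and a $C^1$ chart
$\psi:B\to\Rb^q$ in which $G$ is almost everywhere conformal to the Euclidean
metric.
\end{prop}
\begin{proof}
By Corollary \ref{mean} and Fatou's lemma,
$\liminf_{t\to\infty}K(o,o_t(x),x)<\infty$ for almost every $x$. Choose such a
point $x_*$ at which $G$ is positive definite and approximately continuous.
Choose $t_k\to\infty$ with $K(o,o_{t_k}(x_*),x_*)$ bounded, and $\g_k\in\G$ with
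$\g_k^{-1}(o_{t_k}(x_*))\in D$. Put
\[
f_k=\rho(\g_k),\qquad \zeta_k=\g_k^{-1}o,\qquad x_k=f_k^{-1}(x_*).
\]
Then $f_k^*g_o=g_{\zeta_k}$ and $f_k^*\nabla_o=\nabla_{\zeta_k}$. The linear maps
$Df_k(x_k)$ have bounded distortion, because
\begin{equation}\label{dist}
K(\zeta_k,o,x_k)=K(o,\g_ko,x_*)\le C .
\end{equation}

Pass to a subsequence with $\zeta_k\to\eta\in\del X$ and $x_k\to x_\infty$. The
ray from $\zeta_k$ to $\phi^{-1}x_k$ meets $D$, so $\eta\ne\phi^{-1}x_\infty$.
Hence Lemma \ref{contr} applies, with a fixed $R$, to $z=\zeta_k$ for large $k$
and to all $x$ in a small coordinate ball $B$ around $x_\infty$.

The first estimate of that lemma shows that $Df_k\to0$ uniformly on $B$, so
$f_k(B)$ shrinks to $x_*$. Take smooth coordinates centered at $x_*$. Let $N_k$
and $N$ denote the Christoffel symbols of $\nabla_{\zeta_k}$ on $B$ and of
$\nabla_o$ near $x_*$. The identity $f_k^*\nabla_o=\nabla_{\zeta_k}$ reads
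\[
D^2f_k(a,b)=Df_k\,N_k(a,b)-(N\circ f_k)(Df_k\,a,Df_k\,b).
\]
By the second estimate the $N_k$ are uniformly bounded, so
$|D^2f_k|\le C|Df_k|$ on $B$. Put $r_k=|Df_k(x_k)|$. By Gronwall's inequality
the maps $\psi_k=f_k/r_k$ are bounded in $C^2(B)$. A subsequence converges in
$C^1$ to a map $\psi$, and $D\psi(x_\infty)$ is invertible by \eqref{dist}.
Shrink $B$ so that $\psi$ and the $\psi_k$, for large $k$, are uniformly
bi-Lipschitz embeddings.

Let $G_k$ be the metric whose matrix at $u\in\Rb^q$ is $G(r_ku)$. Since
$r_k\to0$, approximate continuity gives $G_k\to G(0)$ in measure on bounded
sets. Hence $\psi_k^*G_k\to\psi^*G(0)$ in measure on $B$. But $\psi_k^*G_k$ is a
multiple of $f_k^*G$, so it is conformal to $G$. Thus $G$ is conformal to
$\psi^*G(0)$ almost everywhere on $B$. It remains to compose $\psi$ with a
linear map.
\end{proof}

\begin{cor}\label{C1}
The homeomorphism $\phi$ is a $C^1$ diffeomorphism.
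\end{cor}
\begin{proof}
The action $\rho$ is minimal by \eqref{conj}, so the charts
$\psi\circ\rho(\g)$ cover $S$. Their transition maps are $C^1$ and conformal
almost everywhere, hence everywhere. If $q\ge3$ they are locally M\"obius, by
Liouville's theorem for $C^1$ maps \cite{ha58}. Since $S$ is compact and simply
connected, the developing map is then a conformal $C^1$ diffeomorphism $H$ onto
the round sphere. If $q=2$, such an $H$ is given by the uniformization theorem.

So $\rho_1=H\rho H^{-1}$ is an action by M\"obius transformations. It is
topologically conjugate to $\rho_0$. Therefore it is faithful, and it is
properly discontinuous and cocompact on triples of distinct points. This means
that $\rho_1(\G)$ is a cocompact lattice. By Mostow's theorem \cite{mo73}, an
isomorphism between cocompact lattices in dimension $q+1\ge3$ is conjugation by
an isometry. After changing $H$ we thus have $\rho_1=\rho_0$. By uniqueness,
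$\phi=H^{-1}$.
\end{proof}

\section{Local rigidity}\label{S:rig}

From now on $r$ is an integer $\ge2$, or $\infty$, or $\omega$.

\begin{lemma}\label{boot}
Let $q\ge1$. Suppose that \eqref{conj} holds, where $\phi$ is a $C^1$
diffeomorphism and $\rho$ is of class $C^r$. Then $\phi$ is a $C^r$
diffeomorphism. If $r$ is finite, $\rho\to\rho_0$ in $C^r$ and $\phi\to id$
uniformly, then $\phi\to id$ in $C^r$.
\end{lemma}
\begin{proof}
Choose a loxodromic $\g\in\G$ and a stereographic coordinate in which
$\rho_0(\g)$ is a linear contracting similarity $A_0$. Write $f=\rho(\g)$ in an
analytic coordinate $u$ centered at $\phi(0)$. Put $M=D\phi^{-1}(0)$ and
$A=Df(0)=M^{-1}A_0M$. For small $u$ we have
$f^k(u)=\phi(A_0^k\phi^{-1}u)=O(\|A_0\|^k)$. Hence
\begin{equation}\label{lin}
\phi^{-1}(u)=A_0^{-k}\phi^{-1}(f^ku)=M\lim_{k\to\infty}A^{-k}f^k(u).
\end{equation}

Choose a norm and a number $b<1$ with $\|A\|<b$ and $b^2\|A^{-1}\|<1$. Choose a
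ball around $0$ on which $\|Df\|\le b$. Let $l\le r$ be finite. On this ball
$\|f^k\|_{C^l}\le Cb^k$. Indeed, this is clear for $l=1$, and for $l\ge2$ the
chain rule and induction on $l$ give
$\|D^lf^{k+1}\|\le b\|D^lf^k\|+Cb^{2k}$. The map $E=f-A$ vanishes at $0$
together with its derivative. So for $l\ge2$
\[
\|A^{-k-1}f^{k+1}-A^{-k}f^k\|_{C^l}=\|A^{-k-1}E\circ f^k\|_{C^l}
\le C\|E\|_{C^l}\bigl(b^2\|A^{-1}\|\bigr)^k .
\]
Thus the limit in \eqref{lin} exists in $C^l$. If $r=\omega$, it is uniform on a
complex ball. So $\phi^{-1}$ is $C^r$ near $\phi(0)$. By equivariance and
minimality it is $C^r$ everywhere.

For the last assertion let $u$ be a translate of the stereographic coordinate.
The norm, the number $b$, the ball and the constants can be chosen
independently of $\rho$ near $\rho_0$. Since $E\to0$ in $C^r$, the map
$\lim A^{-k}f^k$ tends to the identity in $C^r$. Since $\phi\to id$ uniformly,
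also $M\to id$. So $\phi^{-1}\to id$ in $C^r$ on a fixed open set, and finitely
many translates of this set cover $S$.
\end{proof}

Corollary \ref{C1} and Lemma \ref{boot} together give our main result.

\begin{thm}\label{main}
Let $\G$ be a cocompact lattice in the isometry group of real hyperbolic space
of dimension $q+1\ge3$, and let $\rho_0$ be its action on the sphere at
infinity $S^q$. There is a neighborhood $\mathcal U$ of $\rho_0$ in
$\mathrm{Hom}(\G,\mathrm{Diff}^2(S^q))$ such that every $\rho\in\mathcal U$ of
class $C^r$, $r=2,3,\dots,\infty,\omega$, is conjugate to $\rho_0$ by a unique
$C^r$ diffeomorphism. For $r\ne\omega$ this diffeomorphism tends to the identity
in $C^r$ when $\rho$ tends to $\rho_0$ in $C^r$.
\end{thm}

\begin{cor}
Let $\mathcal F_0$ be the weak stable foliation of the geodesic flow of a
closed hyperbolic manifold of dimension at least $3$. Every smooth foliation
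whose tangent plane field is sufficiently $C^2$-close to that of $\mathcal F_0$
is diffeomorphic to $\mathcal F_0$.
\end{cor}
\begin{proof}
The unit tangent bundle is $\G\backslash(X\times S)$, and $\mathcal F_0$ is the
suspension of $\rho_0$. A nearby foliation is transverse to the fibers, so it is
the suspension of a smooth action $C^2$-close to $\rho_0$. Smoothly conjugate
actions have diffeomorphic suspensions.
\end{proof}

\section{Actions on the circle}\label{S:circle}

Now let $q=1$ and $\G\subset PSL_2(\Rb)$. Let $\rho$ be any $C^2$ action of the
form \eqref{conj}; we no longer assume that it is close to $\rho_0$. There is no
conformal distortion in this case. We use only the truncation at weight $q$:
quantities of weight one have bounded integrals over horocycles, and smaller
ones disappear in the limit.

Let $I\subset S$ be a closed arc and $\ell(z)$ its length in the metric $g_z$.
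Let $J$ be a closed arc disjoint from $I_0=\phi^{-1}I$. Use half-plane
coordinates $z(y,t)=(y,e^{-t})$ with $\infty\in I_0$, and put
$\Sigma=\{z(y,t): y\in J,\ t\ge0\}$. Constants may now depend on $I$ and $J$.

\begin{lemma}\label{length}
The function $\ell$ tends to $0$ uniformly on $\Sigma$ as $t\to\infty$. If a
smooth function $u$ on $\Sigma$ satisfies $|du|\le M\ell$, then its oscillation
is at most $CM$. If moreover $|du|/\ell\to0$ uniformly as $t\to\infty$, then $u$
converges uniformly to a constant.
\end{lemma}
\begin{proof}
Fix $t$. Choose points $\zeta_i=z(y_i,t)$, with the $y_i$ spaced by $e^{-t}$
along $J$, and choose $\g_i$ with $\g_i^{-1}\zeta_i\in D$. Then $\ell(\zeta_i)$ is
comparable to the $g_o$-length of $\phi(\g_i^{-1}I_0)$.

Every ray from $\zeta_i$ to a point of $I_0$ is at bounded distance from $o$ at
time $t$. So if $\xi\in\g_i^{-1}I_0$, then $\g_i^{-1}o$ is at bounded distance
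from the point at time $t$ on the ray from $o$ to $\xi$. It follows that the
arcs $\g_i^{-1}I_0$ have length $O(e^{-t})$, so $\ell\to0$. Since $\G$ is discrete,
it also follows that each $\xi$ lies in a bounded number of these arcs. Thus
$\sum_i\ell(\zeta_i)\le C$, and by \eqref{bounds}
\begin{equation}\label{sum}
\int_J\ell(z(y,t))\,e^t\,dy\le C .
\end{equation}

By \eqref{sum} the oscillation of $u$ on the level $t$ is at most $C$ times the
maximum of $|du|/\ell$ on that level. Also by \eqref{sum}, the $t$-derivative of
the mean value of $u$ over $J$ is at most $CMe^{-t}$ in absolute value. Both
assertions about $u$ follow.
\end{proof}

Denote by $[x_1,x_2,x_3,x_4]=|x_1-x_3||x_2-x_4|/(|x_1-x_4||x_2-x_3|)$ the
cross-ratio, on the line or on the unit circle $S$. We abbreviate it to $[x_i]$.

\begin{prop}\label{cross}
For every closed arc $I$ there is an increasing $C^1$ chart $\psi_I:I\to\Rb$
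with the following property. If $x_1,\dots,x_4\in I$ are distinct and $\g_ko$
tends to a point of $S\setminus\phi^{-1}I$, then
\begin{equation}\label{eqcross}
[\rho(\g_k)^{-1}x_i]\to[\psi_I(x_i)].
\end{equation}
\end{prop}
\begin{proof}
For $x,x'\in I$ put $u(z)=\log j(z,x)-\log j(z,x')$. The $1$-form
$d\log j(z,x)$ is $\G$-invariant and is $C^1$ in $x$. So its $x$-derivative is
bounded with respect to $g_z$, and $|du|$ is at most $C$ times the $g_z$-length
of $[x,x']$. By Lemma \ref{length}, $|u|\le C$ on $\Sigma$, uniformly in $x,x'$.
Hence the $g_z$-length of $[x,x']$ is at most $C|x-x'|\ell(z)$. A second
application of the lemma gives $|u|\le C|x-x'|$.

Take a sequence with $\g_ko$ tending to an interior point of $J$. The
derivative of $\rho(\g_k)^{-1}$ is $j(\g_ko,\cdot)$. We have just shown that its
logarithm is uniformly Lipschitz on $I$. So after affine rescaling in the
angular coordinate, a subsequence of the maps $\rho(\g_k)^{-1}|_I$ converges in
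$C^1$ to a chart $\psi_I$. As $\ell(\g_ko)\to0$, \eqref{eqcross} holds for this
subsequence.

It remains to see that the limit does not depend on the sequence. Consider
\[
v(z)=\sum_\g\lb(\g^{-1}z)\log[\rho(\g)^{-1}x_i].
\]
For a $C^2$ diffeomorphism $f$, the function $\log(|fa-fb|/|a-b|)$ extends to a
$C^1$ function on $S\times S$. So $f$ changes the logarithm of the cross-ratio of
four points in an arc of length $\ell$ by $o(\ell)$, uniformly as $\ell\to0$. Two
elements $\g$ which contribute to $v$ at the same $z$ differ by an element of a
fixed finite set. Hence the corresponding logarithms differ by $o(\ell(z))$.
Since $\sum_\g d\lb(\g^{-1}z)=0$, we get $|dv|=o(\ell)$ and
$v(\g o)-\log[\rho(\g)^{-1}x_i]=o(\ell(\g o))$. By Lemma \ref{length}, $v$ has
the same limit at all interior points of $J$. The arc $J$ is arbitrary, so
\eqref{eqcross} follows.
\end{proof}

\begin{thm}\label{circle}
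Let $\G\subset PSL_2(\Rb)$ be a cocompact lattice and $r\ge2$. Every $C^r$ action
of $\G$ on the circle which is topologically conjugate to the standard one is
$C^r$-conjugate to the action of a cocompact Fuchsian group.
\end{thm}
\begin{proof}
By \eqref{eqcross}, the charts $\psi_I$ and $\psi_{I'}$ define the same
cross-ratio on $I'$ if $I'\subset I$. So do $\psi_I$ and
$\psi_{\rho(\g)I}\circ\rho(\g)$ on $I$. These charts therefore form a
$\rho$-invariant projective structure. Let $H:\widetilde S\to\Rb P^1$ be its
developing map. Let $\widetilde\G$ be the group of all lifts of elements of
$\rho(\G)$, and let $\sigma:\widetilde\G\to PSL_2(\Rb)$ be the holonomy.

The map $H$ lifts to an embedding into the universal cover of $\Rb P^1$. The
kernel of $\sigma$ acts there by deck transformations, so it is abelian. The
generator $\tau$ of $\pi_1(S)$ is central in $\widetilde\G$, and nontrivial
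elements of $PSL_2(\Rb)$ have abelian centralizers. As $\G$ is not solvable, we
conclude that $\sigma(\tau)=1$.

So $H$ descends to a covering $S\to\Rb P^1$. It is injective on every closed arc,
hence it is a $C^1$ diffeomorphism. As in Corollary \ref{C1}, $H\rho H^{-1}$ is
the action of a cocompact lattice. Apply Lemma \ref{boot} to this lattice.
\end{proof}

An orientation-preserving $C^2$ action of the fundamental group of a closed
oriented surface of genus $g\ge2$ with Euler number $\pm(2g-2)$ is topologically
conjugate to a Fuchsian action, by theorems of Matsumoto \cite{ma87} and Ghys
\cite{gh87}. This gives the following.

\begin{cor}
Every $C^2$ action of a closed surface group of genus at least $2$ on the circle
with maximal Euler number is $C^2$-conjugate to a Fuchsian action.
\end{cor}

\section{Relation with secondary classes}\label{S:weil}

Nothing in this section is needed for the proofs. In local frames a
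diffeomorphism with derivative $h$ transforms a connection matrix $N$ into
$h^{-1}Nh+h^*\theta$, where $\theta$ is the Maurer-Cartan form of $GL_q(\Rb)$.
Thus \eqref{defg} is a version of the simplicial connection $\sum t_i\theta_i$
used in \cite[\S6]{go02}, pulled back by the derivative cocycle, with
barycentric coordinates $\lb(\g^{-1}z)$. The family $\nabla_z$ is a Bott
connection for the suspension of $\rho$, and $\W$ is the component of type
$(1,1)$ of its curvature.

The corresponding component of $c_1$ is a multiple of $P$. So the form $c_1^q$,
which enters the Godbillon-Vey class $h_1c_1^q$, corresponds to
$P(a_1)\wedge\dots\wedge P(a_q)$. The proof of Proposition \ref{flux} applied
to this form gives \eqref{eqflux} without the factor $K$, which only expresses
that $S$ has finite volume. The form \eqref{defw} has the same weight $q$ under
dilations of $T_xS$, but it transforms nontrivially under $SL(T_xS)$. This is
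the source of the factor $K$.

\begin{rem}
For $q\ge2$, closeness to $\rho_0$ enters the proof that $\phi$ is smooth only
through Sullivan's theorem and Lemma \ref{close}. We do not know whether
Theorem \ref{main} holds for all $C^2$ actions topologically conjugate to
$\rho_0$. Lattices in the other groups of rank one are not treated here.
\end{rem}

\end{document}
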